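\documentclass[oneside,10pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pt}{\partial}
\newcommand{\vare}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\wt}{\mathrm w}
\newcommand{\sv}{\mathsf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
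\newcommand{\cW}{\mathcal W}

\title[Energy cascade near the ground state on $\R\times\T$]{Energy cascade near the ground state for focusing intercritical NLS on a waveguide manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the focusing intercritical NLS
\[
i\pt_tu+\Delta_{x,y}u=-|u|^\alpha u
\]
on the waveguide manifold $\R_x\times\T_y$. Below the ground state energy, solutions with positive semivirial are known to scatter. We show that, for large even $\alpha$ and large mass, weak turbulence occurs arbitrarily close to this threshold. We construct global solutions which stay in an arbitrarily small $H^1$-neighborhood of the ground state orbit and for which a fixed amount of energy remains trapped on the soliton while moving to infinite frequency in $y$. Sobolev norms of order slightly larger than one grow like a power of $t$. In particular, soliton resolution fails along every sequence of times, even when the solitons are replaced by the elements of an arbitrary compact set. The cascade is driven by a resonance of order twelve between trapped modes and incoming radiation. The required Fermi golden rule is proved, and no spectral assumption is made.
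\end{abstract}

\section{Introduction}
This paper concerns the dynamics of the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\pt_tu+\Delta_{x,y}u=-|u|^\alpha u
\end{equation}
on $\R^d_x\times\T_y$, $\T=\R/2\pi\Z$, just above the ground state threshold, in the intercritical range $\frac4d<\alpha<\frac4{d-1}$. For the defocusing equation in this range, Tzvetkov and Visciglia \cite{TV} proved that all $H^1$ solutions scatter. For \eqref{nls}, let $M(u)$ and $E(u)$ be the mass and the energy, and put
\[
\mathcal V(u):=\|\nabla_xu\|_2^2-\tfrac{\alpha d}{2(\alpha+2)}\|u\|_{\alpha+2}^{\alpha+2},\qquad
m_c:=\inf\{E(u):M(u)=c,\ \mathcal V(u)=0\}.
\]
Luo determined the dynamics below $m_c$.

\begin{theorem}[Dynamics below ground states, \cite{Luo1,Luo2}]\label{thm luo}
The infimum $m_c$ is attained by standing waves, and these are independent of $y$ when $c$ is large. A solution with $E(u)<m_{M(u)}$ scatters if $\mathcal V(u(0))>0$. It blows up in finite time if $\mathcal V(u(0))<0$ and $|x|u(0)\in L^2$.
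\end{theorem}

The natural next question is whether the waveguide equation still behaves like the Euclidean one above $m_c$. Soliton resolution predicts that a bounded global solution splits into a free wave and finitely many solitons. In a weaker form of this prediction, the solitons are replaced by translates of elements of a compact subset of $H^1$. Tao \cite{Tao} proved this weak form for intercritical NLS on $\R^n$, $n\ge5$. Either form implies that no energy escapes to infinite frequency. We show that on the waveguide this conclusion fails arbitrarily close to the ground state.

From now on $d=1$, so that the intercritical range is $\alpha>4$. Write $\alpha=2\sigma$, $q=\sigma+1$ and
\[
Q_\beta(x):=\big(q\beta\operatorname{sech}^2(\sigma\sqrt\beta x)\big)^{1/\alpha}.
\]
The mass of $Q_\beta$ tends to infinity as $\beta\to0$, so $Q_\beta$ is the ground state of Theorem \ref{thm luo} when $\beta$ is small. Let $\phi_\beta>0$ be the $L^2(\R)$-normalized ground state of $-\pt_x^2-qQ_\beta^\alpha$.

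\begin{theorem}[Energy cascade near the ground state]\label{main}
Let $\alpha\ge10^4$ be an even integer and $s=\frac{151}{150}$. For every sufficiently small $\beta>0$ and every sufficiently small $\vare>0$ (depending on $\beta$) there is a solution $u\in C([0,\infty);H^s(\R\times\T))$ of \eqref{nls}, even in $x$, with the following properties.
\begin{enumerate}
\item[(i)] There is a real function $\theta$ with $\sup_{t\ge0}\|u(t)-e^{i\theta(t)}Q_\beta\|_{H^1}\lesssim_\beta\vare$.
\item[(ii)] There are $u_+\in H^s$ and complex functions $z_j$ such that, with $\ell_j:=(-2)^j+1$,
\[
\lim_{t\to\infty}\Big\|u(t)-e^{i\theta(t)}Q_\beta-e^{it\Delta_{x,y}}u_+-\phi_\beta(x)\sum_jz_j(t)e^{i\ell_jy}\Big\|_{H^s}=0.
\]
\item[(iii)] At each time at most three $z_j(t)$ are nonzero. For these, $|\ell_j|\sim t^{15/344}$ as $t\to\infty$, and
\[
\lim_{t\to\infty}\sum_j\ell_j^2|z_j(t)|^2=\vare^2.
\]
\end{enumerate}
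\end{theorem}

\begin{corollary}[Failure of soliton resolution]\label{cor}
Let $c=M(Q_\beta)$. The solution of Theorem \ref{main} is bounded in $H^1$ and satisfies $|M(u)-c|+|E(u)-m_c|\lesssim_\beta\vare$. Moreover,
\[
\|u(t)\|_{H^{\rho}}\sim t^{\frac{15}{344}(\rho-1)}\quad(1\le\rho\le s,\ t\to\infty),\qquad
\inf_N\liminf_{t\to\infty}\|\mathbf 1_{|D_y|>N}\,u(t)\|_{H^1}^2\ge2\pi\vare^2 .
\]
There is no sequence $t_n\to\infty$ along which $u(t_n)$ is, up to an error tending to zero in $H^1$, the sum of a fixed free wave and a bounded number of translates of elements of a compact subset of $H^1$.
\end{corollary}

Scattering solutions have no energy at infinite frequency. So for these masses and powers the scattering threshold of Theorem \ref{thm luo} is also the threshold for energy cascades.

We comment on related work. Transfer of energy through successive generations of resonant modes goes back to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Unbounded Sobolev orbits were found by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} for the long-range cubic NLS on $\R\times\T^m$, $m\ge2$, and recently by Chen \cite{Chen} on $\T^2$. These results concern norms above the energy, whose growth needs only a vanishing amount of energy at high frequency. In Theorem \ref{main} a fixed amount of energy escapes, there is one periodic direction, and small solutions scatter. The recent counterexamples to fixed-profile soliton resolution for energy-critical equations \cite{CHS,Shape} have a localized part which keeps changing its shape. Here the localized part loses compactness altogether. The behavior also contrasts with that on $\R$, where Krieger and Schlag \cite{KS} constructed a stable manifold of solutions which scatter to a soliton. We use their linear estimates.

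The mechanism is as follows. The soliton traps a mode $\phi(x)e^{i\ell y}$ for each $\ell\ne0$. The frequencies $\ell_j$ satisfy
\[
8\ell_j+2\ell_{j+1}+(-4)=\ell_{j+2}+5,\qquad 8\ell_j^2+2\ell_{j+1}^2+(-4)^2=\ell_{j+2}^2+5^2 .
\]
Hence, by absorbing radiation with $y$-frequency $-4$, ten trapped quanta can merge into one quantum of higher frequency and one of frequency $5$. The surplus mass goes to the soliton. This is a time-reversed instance of the radiation damping of \cite{Sigal,BP,SW}. We describe it by a refined profile in the sense of Cuccagna and Maeda \cite{CM}, which here involves small divisors. The shift $+1$ in $\ell_j$ closes the channel through which high-frequency quanta would be radiated at a comparable or higher rate.

The main difficulty is to keep infinitely many trapped modes under control for all time. We do not prove that the approximate solution is stable. Instead we add two weak waves to the solution, a pump and a probe, whose product can exert any small resonant force on the trapped modes. The probe is chosen by a fixed point argument so that this force cancels all resonant errors.

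The result is limited to $d=1$ and large even powers, and it says nothing about generic or smooth data. The size of $\alpha$ is needed because the probe decays very slowly in $L^\infty$. We have not optimized the exponents.

\subsection{Notation and definitions}
Put $\kappa=\beta^{-1/2}$. After rescaling $t$, $x$ and $u$, equation \eqref{nls} becomes
\begin{equation}\label{eq}
i\pt_tu+\Delta_\kappa u+f(u)=0,\qquad \Delta_\kappa:=\pt_x^2+\kappa^2\pt_y^2,\quad f(u):=u^q\bar u^\sigma,
\end{equation}
and the soliton becomes $Q:=Q_1$. We solve \eqref{eq} for $t\ge T$. All functions are even in $x$, and $\la\cdot,\cdot\ra$ is the inner product of $L^2_x$. For $|\omega-1|\le\frac1{10}$ let
\[
V_\omega:=qQ_\omega^\alpha,\quad W_\omega:=\sigma Q_\omega^\alpha,\quad h_\omega:=-\pt_x^2-V_\omega,\quad
f_\omega(z):=f(Q_\omega+z)-f(Q_\omega)-f(z).
\]
Every monomial of the polynomial $f_\omega$ contains a factor $Q_\omega$, and its linear part is $V_\omega z+W_\omega\bar z$. The subscript of $V,W,h,\phi$ is dropped when $\omega=1$, and $Q':=\pt_\omega Q_\omega|_{\omega=1}$.

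The operator $h$ has the P\"oschl--Teller potential $-q^2\operatorname{sech}^2\sigma x$. Define $\mu>0$ by $\sqrt\mu(\sqrt\mu+\sigma)=q^2$. Then $\frac\sigma2<\sqrt\mu<\sigma$, so $h$ has no zero resonance and exactly one eigenvalue $-\mu$, with eigenfunction $\phi=C\operatorname{sech}^{\sqrt\mu/\sigma}(\sigma x)$. Let $P_c:=1-\la\cdot,\phi\ra\phi$. For $E>0$ let $\psi_E$ be the even solution of $h\psi_E=E\psi_E$ with $\psi_E(0)=1$.

\subsubsection*{The parameters}
We set $\delta:=1/3440$. After $\alpha$, we choose in this order a large frequency $\nu$, a large $\kappa$, a small $\vare$ and a large integer $j_0$. We put $T:=2^{344j_0/15}$ and $t_*:=\max(t,T)$. Implicit constants never depend on $j_0$ or $t$. Those in $O(\kappa^{-n})$ are also independent of $\kappa$ and $\vare$, and those in $O(\vare)$ are independent of $\vare$. The symbol $o(1)$ refers to $j_0\to\infty$.

\subsubsection*{The spaces}
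Let $\cA_t$ be the space $H^s(\T)$ with the Fourier weight
\[
\mathfrak a_t(\ell):=\la\ell\ra^{3/4}+t_*^{-3\delta}|\ell|^s .
\]
Since $\mathfrak a_t(\ell+\ell')\lesssim\mathfrak a_t(\ell)+\mathfrak a_t(\ell')$ and $\sum\mathfrak a_t^{-2}\lesssim1$, it is an algebra uniformly in $t$. Define
\[
Z_t:=H^2_x(\R;\cA_t),\qquad X_t:=\la x\ra^{10}Z_t,\qquad Y_t:=\la x\ra^{-10}Z_t .
\]
Then $Y_t\subset Z_t\subset X_t$, and $Q_\omega$ times a product of elements of $X_t$ lies in $Y_t$. Let $X^\rho$ have the norm $\sup_{t\in\R}t_*^\rho\|F(t)\|_{X_t}$, and define $Y^\rho$ and $\cA^\rho$ in the same way. We write $F_0$ for the mean of $F$ in $y$. The \emph{spectrum} of a function is the support of its Fourier transform in time, normalized so that $e^{-i\tau t}$ has spectrum $\{\tau\}$. Finally, $\chi$ is a smooth, real, even cutoff supported in $[-1,1]$ and equal to $1$ near $0$.

\section{Linear estimates and a right inverse for the linearized operator}
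We first recall known facts. The $H^2$ versions of the decay estimates follow from the $L^2$ versions by commuting with the generator.

\begin{lemma}[Linear estimates]\label{known}
\leavevmode
\begin{enumerate}
\item[(i)] (\cite{Schlag}) We have $\|\la x\ra^{-10}e^{ith}P_cg\|_{H^2}\lesssim\la t\ra^{-3/2}\|\la x\ra^{10}g\|_{H^2}$.
\item[(ii)] (\cite{KS}) Let $A\eta:=i(\pt_x^2\eta-\eta+V\eta+W\bar\eta)$. As a real space, $H^2_{\rm even}(\R)$ is the direct sum of three invariant subspaces. The first is spanned by $iQ$ and $Q'$, and $A^2=0$ on it. The second is spanned by two eigenfunctions with nonzero real eigenvalues of opposite sign. On the third, $e^{tA}$ is uniformly bounded and satisfies the estimate in \textup{(i)}. The projections onto the first two subspaces have Schwartz kernels.
\item[(iii)] (Limiting absorption) For each $n\geq 0$, the resolvent $R_\omega(E):=(h_\omega-E+i0)^{-1}$ is a $C^2$ function of $(\omega,E)$, $E\notin\{0,-\mu\omega\}$, with values in the operators $\la x\ra^{-10}H^n\to\la x\ra^{10}H^n$. Together with its derivatives it is $O(|E|^{-1/2})$ as $E\to+\infty$ and $O(|E|^{-1})$ as $E\to-\infty$. Its restriction to $\phi_\omega^\perp$ is regular at $-\mu\omega$.
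\end{enumerate}
\end{lemma}

By a $TT^*$ argument, (i) gives for every interval $I$
\begin{equation}\label{kato}
\Big\|\int_Ie^{ith}P_cF(t)\,dt\Big\|_{H^2}\lesssim\|\la x\ra^{10}F\|_{L^2(I;H^2)} .
\end{equation}
For the free flow acting on functions with Fourier support in $|\xi|\ge\frac12$, integration by parts gives (i) with the rate $\la t\ra^{-9}$, and hence also \eqref{kato}. These estimates extend to functions with values in a Hilbert space.

Call an operator \emph{admissible} if it has the form $F\mapsto\int k(d\tau)F(t+\tau)$, where the operators $k$ are real-linear and commute with $\pt_y^2$, and
\[
\int(1+\tau_-)^3\|k(d\tau)\|<\infty,\qquad\tau_-:=\max(-\tau,0).
\]
This quantity is submultiplicative under composition. For $t'\ge t$ we have $\mathfrak a_{t'}\le\mathfrak a_t\le(t'_*/t_*)^{3\delta}\mathfrak a_{t'}$. Hence admissible operators are bounded on the spaces with exponent $\rho\in[3\delta,3]$. The values of a bounded input at times before $t-t_*/8$ contribute $O(t_*^{-3})$ to the output at time $t$.

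Define
\[
\cD:=i\pt_t-h+\kappa^2\pt_y^2-1,\qquad\cL\eta:=\cD\eta+W\bar\eta,\qquad D:=i\pt_t+\kappa^2\pt_y^2+\mu-1 .
\]
Thus $\cL$ is the linearization of \eqref{eq} at $e^{it}Q$, and $\cD(\phi\zeta)=\phi D\zeta$ for $\zeta=\zeta(t,y)$. The operator
\[
\cG F(t):=i\int_0^\infty e^{i\tau(h-\kappa^2\pt_y^2+1)}P_cF(t+\tau)\,d\tau
\]
is admissible from $Y$ to $X$, and $\cD\cG=P_c$.

On functions of mean zero put $\Lambda:=1-\Delta_\kappa$ and $\cB\eta:=\frac12\Lambda^{-1}(W\bar\eta)$. Using $i\pt_t\bar\eta=-(\Lambda-V)\bar\eta-\overline{\cD\eta}$, we find
\begin{equation}\label{B}
\cL(1+\cB)\eta=(1-\cB)\cD\eta+\mathcal R\eta,\qquad
\mathcal R\eta:=\tfrac12\Lambda^{-1}\big(VW\bar\eta-[\pt_x^2,W]\bar\eta\big)+V\cB\eta+W\overline{\cB\eta}.
\end{equation}
Both $\cB$ and $\mathcal R$ have norm $O(\kappa^{-1})$ from $X_t$ to $Y_t$, since $\Lambda^{-1}$ and $\Lambda^{-1}\pt_x$ are $O(\kappa^{-1})$ on the nonzero $y$-modes.

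\begin{lemma}[Right inverse modulo resonant forces]\label{inverse}
For large $\kappa$ there are admissible operators $\cK:Y\to X$, $F\mapsto g[F]$ and $F\mapsto m_1[F],m_2[F]$, bounded uniformly in $\kappa$, such that
\[
\cL\cK F=F-\Pi F,\qquad \Pi F:=\phi\,\chi(D)g[F]-m_1[F]Q+im_2[F]Q' .
\]
The function $g[F]$ of $(t,y)$ has mean zero, depends only on $F-F_0$, and equals $\la F-F_0,\phi\ra$ up to an admissible operator of norm $O(\kappa^{-1})$. The real functions $m_1[F],m_2[F]$ of $t$ depend only on $F_0$ and are values of $\chi(i\pt_t)$. The operator $\cK$ commutes with taking the mean, and
\begin{equation}\label{PcK}
P_c\cK F=\cG\cD\cK F,\qquad \cD\cK F=F-\Pi F-W\overline{\cK F}.
\end{equation}
\end{lemma}

\begin{proof}
The functions $(1-\chi(\tau))\tau^{-n}$, $n=1,2$, have bounded and rapidly decreasing Fourier transforms. Suppose first that $F_0=0$, and let
\[
\cG_1F:=\cG F+\phi\,\tfrac{1-\chi(D)}{D}\la F,\phi\ra .
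\]
By \eqref{B}, $\cL(1+\cB)\cG_1F=(1+\mathcal S)F-\phi\chi(D)\la F,\phi\ra$, where $\mathcal S$ is admissible on $Y$ with norm $O(\kappa^{-1})$. We put $F':=(1+\mathcal S)^{-1}F$, $\cK F:=(1+\cB)\cG_1F'$ and $g[F]:=\la F',\phi\ra$.

If $F=F_0$, then $\cL=i(\pt_t-A)$, and we split $-iF$ according to Lemma \ref{known}(ii). On the third subspace we integrate from $t=+\infty$. On the second we use the exponentially decaying Green function. To the component in the first we apply $(\pt_t^{-1}+A\pt_t^{-2})(1-\chi(i\pt_t))$. What remains is $\chi(i\pt_t)$ applied to that component, and we write it as $im_1Q+m_2Q'$.

If $F$ has compact support in time, then $\|\cK F(t)\|_{L^2}\to0$ as $t\to+\infty$, and Duhamel's formula gives \eqref{PcK}. Both sides are admissible, so \eqref{PcK} holds for all bounded $F$.
\end{proof}

We also need to allow a slowly drifting phase. Let $\vt(t)$ be real, with
\begin{equation}\label{vt}
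|\dot\vt|\le t_*^{-7\delta},\qquad|\ddot\vt|\le t_*^{-1}.
\end{equation}
Put $\cL_\vt:=\cL-\dot\vt$, $\cG_\vt:=e^{-i\vt}\cG e^{i\vt}$ and $\cK_\vt F:=\cK F+(\cG_\vt-\cG)\cD\cK F$.

\begin{lemma}[Drifting phase]\label{drift}
For $3\delta\le\rho\le2$ we have $\cL_\vt\cK_\vt F=F-\Pi F+\cT F$, and the operators $\cK_\vt-\cK:Y^\rho\to X^{\rho+3\delta}$ and $\cT:Y^\rho\to Y^{\rho+3\delta}$ are bounded. If $\rho\ge\frac12+4\delta$, then $\|\cK_\vt F(t)\|_{H^2_xH^s_y}\lesssim t^{-\delta}\|F\|_{Y^\rho}$ for $t\ge T$.
\end{lemma}

\begin{proof}
Let $J:=\cD\cK F\in Y^\rho$. By \eqref{PcK}, $\cK_\vt F=(1-P_c)\cK F+\cG_\vt J$, and $(\cD-\dot\vt)\cG_\vt=P_c$. This gives the identity with
\[
\cT F=-\dot\vt(1-P_c)\cK F+W\overline{(\cG_\vt-\cG)J}.
\]
The gain follows from $\int_0^\infty\la\tau\ra^{-3/2}\min(1,\tau t_*^{-7\delta})\,d\tau\lesssim t_*^{-7\delta/2}$. The last claim follows from \eqref{kato}, since $\|\la x\ra^{10}J(t)\|_{H_x^2H^s_y}\lesssim t^{3\delta-\rho}\le t^{-1/2-\delta}$.
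\end{proof}

Finally we construct waves with a prescribed trace near the soliton. For $a\in C_c^\infty(0,\infty)$ and $B=B(t,y)$ define
\[
\cF_aB:=a(D-\mu)\,\psi_{D-\mu}(x)\,B,\qquad\cF_{a,\vt}:=e^{-i\vt}\cF_ae^{i\vt}.
\]

\begin{lemma}[Waves]\label{waves}
The operator $\cF_a$ is admissible with values in $X$, uniformly in $\kappa$. For $3\delta\le\rho\le2$, $\cF_{a,\vt}-\cF_a$ maps $\cA^\rho$ to $X^{\rho+7\delta}$. Suppose that $B$ is bounded in $\cA^{1/2+4\delta}$ and vanishes for $t<T/2$. Then $\eta=\cF_{a,\vt}B$ solves $(\cD-\dot\vt)\eta=0$, and for $t\ge T$
\[
\|\eta(t)\|_{H^2_xH^s_y}\lesssim T^{-\delta},\qquad\|\eta(t)\|_{L^\infty_xH^s_y}\lesssim t^{-\delta}.
\]
Moreover, $e^{i(t+\vt)}\eta-e^{it\Delta_\kappa}u_+\to0$ in $H^2_xH^s_y$ as $t\to\infty$, for some $u_+\in H^2_xH^s_y$.
\end{lemma}

\begin{proof}
Up to a unitary group in $y$, the kernel of $\cF_a$ is $k(\tau,x)=\frac1{2\pi}\int e^{i\tau E}a(E)\psi_E(x)\,dE$. On the support of $a$, $\psi_E(x)$ is a combination of $e^{\pm i\sqrt E|x|}$ whose coefficients are bounded together with their derivatives. Integration by parts gives $\|\la x\ra^{-10}k(\tau)\|_{H^2}\lesssim\la\tau\ra^{-9}$, which proves the first two claims. Van der Corput's lemma gives $|k|\lesssim\la\tau\ra^{-1/2}$. Since $\|B(t)\|_{H^s}\lesssim t_*^{-1/2-\delta}$, the $L^\infty_x$ bound follows. By Plancherel's theorem for the eigenfunction expansion of $h$, we have $e^{i(t+\vt)}\eta=e^{-it(h-\kappa^2\pt_y^2)}u_1$ with $u_1=P_cu_1$ and $\|u_1\|_{H_x^2H^s_y}\lesssim\|B\|_{L^2_tH^s_y}\lesssim T^{-\delta}$. Asymptotic completeness for $h$ gives the last claim.
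\end{proof}

\section{Resonance analysis and the refined profile}
In this section $K=(-2)^j$ with $j\ge j_0$. The active frequencies are
\[
k=(k_0,k_1,k_2,k_3):=(5,\,K+1,\,-2K+1,\,4K+1)=(5,\ell_j,\ell_{j+1},\ell_{j+2}).
\]
Let $e_0,\dots,e_3$ be the standard basis of $\Z^4$. For $\gamma\in\Z^4$ put
\[
|\gamma|:=\sum|\gamma_i|,\quad n_\gamma:=\sum\gamma_i,\quad k_\gamma:=\gamma\cdot k,\quad D_\gamma:=\sum\gamma_ik_i^2-k_\gamma^2 .
\]
The following indices play a special role:
\[
\gamma^*:=(1,-8,-2,1),\qquad\gamma^{(n)}:=\big(0,\,1-n^2,\,\tfrac{n(n-1)}2,\,\tfrac{n(n+1)}2\big),\quad n\in\Z .
\]
Note that $\gamma^{(0)},\gamma^{(-1)},\gamma^{(1)}$ are $e_1,e_2,e_3$.

We call $e_0$ and the $\gamma^{(n)}$ \emph{positive letters}, and their negatives \emph{negative letters}. The letters $\pm e_0$ have weight $1$, and $\pm\gamma^{(n)}$ have weight $\max(1,n^2)$. A \emph{word} for $\gamma$ is a nonempty unordered list of letters with sum $\gamma$, and its weight is the sum of their weights. Let $\wt(\gamma)$ be the least weight of a word for $\gamma$. Then $\wt$ is even and subadditive, $\wt(0)=2$ and $\wt(\gamma)\ge|\gamma|/2$. The harmonic with index $\gamma$ will have size $|K|^{-\wt(\gamma)}$.

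\begin{lemma}[Resonances]\label{arith}
Let $|\gamma|\le50$.
\begin{enumerate}
\item[(i)] Either $|D_\gamma|\ge|K|$, or $D_\gamma$ does not depend on $K$. If $D_\gamma=D_{-\gamma}=0$, then $\gamma=0$.
\item[(ii)] We have $D_\gamma=0$ and $n_\gamma=1$ if and only if $\gamma$ is a positive letter.
\item[(iii)] If $0\le D_\gamma<|K|$ and $\wt(\gamma)\le12$, then $\gamma$ is $0$, $\gamma^*$ or a positive letter. Moreover $D_{\gamma^*}=0$, $\wt(\gamma^*)=12$, and the only word for $\gamma^*$ of weight $12$ consists of $e_0$, $e_3$, eight copies of $-e_1$ and two copies of $-e_2$.
\item[(iv)] We have $\wt(\gamma^{(n)})=\max(1,n^2)$, and every word for $\gamma^{(n)}$ with at least two letters has weight at least $\wt(\gamma^{(n)})+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_l:=\gamma_1+(-2)^l\gamma_2+4^l\gamma_3$ for $l=0,1,2$. These numbers determine $\gamma_1,\gamma_2,\gamma_3$ and are congruent modulo $3$. For $\gamma^{(n)}$ they are $(1+3n)^l$. We have
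\[
D_\gamma=(A_2-A_1^2)K^2+2A_1(1-A_0-5\gamma_0)K+A_0+25\gamma_0-(A_0+5\gamma_0)^2 .
\]
This gives the first part of (i). If $D_{\pm\gamma}=0$, then $k_\gamma=0=\sum\gamma_ik_i^2$. This forces $A_1=A_2=0$ and $A_0+5\gamma_0=A_0+25\gamma_0=0$, so $\gamma=0$.

The number $D_\gamma$ is independent of $K$ in exactly two cases:
\begin{itemize}
\item[(a)] $\gamma=\gamma_0e_0+m(0,8,2,-1)$ with $m\in\Z$. Then $D_\gamma=9m+25\gamma_0-(9m+5\gamma_0)^2$.
\item[(b)] $A_2=A_1^2\ne0$ and $A_0=1-5\gamma_0$. Then $D_\gamma=20\gamma_0$, and $\gamma_0=0$ holds if and only if $\gamma$ is one of the $\gamma^{(n)}$.
\end{itemize}
In case (a), $n_\gamma=1$ means $\gamma_0=1-9m$, and then $D_\gamma=144m(1-9m)$. This proves (ii).

For (iii), note that $\wt(\gamma)\ge|\gamma_0|+|A_0|$. Each $\gamma^{(n)}$ has $A_0=1$ and $A_2>0$. So if $A_0=\mp9$ and $\pm A_2\ge0$, a word for $\gamma$ contains letters $\pm\gamma^{(n)}$ of both signs, hence at least $11$ of them, and $\wt(\gamma)\ge|\gamma_0|+11$. This proves the claims on words for $\gamma^*$.

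In case (a), $\wt(\gamma)\le12$ leaves $m=0$, or $|m|=1$ and $|\gamma_0|\le1$. For $m=0$ we have $D_\gamma=25\gamma_0(1-\gamma_0)$, which is nonnegative only for $\gamma\in\{0,e_0\}$. For $\gamma_0=-1,0,1$, the values of $D_\gamma$ are $-32,-72,-162$ if $m=1$, and $-230,-90,0$ if $m=-1$. The last one corresponds to $\gamma^*$. In case (b) we must exclude $\gamma_0\ge1$. If $\gamma_0=1$, then $A_1^2\equiv2$ modulo $3$, which is impossible. If $\gamma_0=2$, then $A_0=-9$ and $\wt(\gamma)\ge13$. If $\gamma_0\ge3$, then $\wt(\gamma)\ge17$.

For (iv), we use that $\gamma_3-\gamma_2=n$ and $\gamma_2+\gamma_3=n^2$ for $\gamma=\gamma^{(n)}$. The second identity gives $\wt(\gamma^{(n)})=\max(1,n^2)$. A word which contains $\pm e_0$ contains both, and deleting them lowers its weight by $2$. Any other word with at least two letters has an odd number of letters, at least one of them negative. This settles $|n|\le1$.

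Let $|n|\ge2$. Each letter $\pm\gamma^{(0)}$ contributes $1$ to the excess of the weight over $n^2$, and every other negative letter contributes at least $2$. So the excess is less than $2$ only for a word $-\gamma^{(0)},\gamma^{(n_1)},\gamma^{(n_2)}$ with $n_1n_2\ne0$. But $n_1+n_2=n$ and $n_1^2+n_2^2=n^2$ imply $n_1n_2=0$.
\end{proof}

We look for a quasi-periodic profile
\[
v=\sum_{|\gamma|\le50}v_\gamma(x)e^{i\gamma\cdot\Theta},\qquad\pt_y\Theta_i=k_i,\qquad\pt_t\Theta_i=-\Omega_i,\qquad\Omega_i=\kappa^2k_i^2+\omega(1-\mu)+\lambda_i .
\]
Put
\[
E_\gamma:=\gamma\cdot\Omega-\kappa^2k_\gamma^2-\omega=\kappa^2D_\gamma+\omega\big(n_\gamma(1-\mu)-1\big)+\gamma\cdot\lambda .
\]
Let $N(v)$ be the sum of the terms of degree $2$ to $24$ in $f_\omega(v)$, and let $N_\gamma$ be its Fourier coefficients in $\Theta\in\T^4$. Given $\varrho\in[0,1]^4$ and $r:=\vare|K|^{-1}\varrho$, we solve
\begin{equation}\label{system}
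\begin{gathered}
(E_\gamma-h_\omega)v_\gamma+W_\omega\overline{v_{-\gamma}}+N_\gamma+i\sum_l\mathbf 1_{\gamma=e_l}G_l\phi_\omega+i\mathbf 1_{\gamma=0}G_*Q_\omega=0,\qquad|\gamma|\le50,\\
\la v_{e_i},\phi_\omega\ra=r_i,\qquad\operatorname{Im}\la v_0,Q_\omega\ra=0,
\end{gathered}
\end{equation}
for $v$ and real numbers $\lambda_i,G_i,G_*$. The number $G_i$ plays the role of $\dot r_i$.

When $E_\gamma=\xi_\gamma^2>0$, with $\xi_\gamma>0$, we invert $h_\omega-E_\gamma$ by $R_\omega(E_\gamma)$. Thus, with $S_\gamma:=(\pt_x^2+E_\gamma)v_\gamma$,
\begin{equation}\label{tail}
v_\gamma=(\pt_x^2+E_\gamma-i0)^{-1}S_\gamma\sim c_\gamma e^{-i\xi_\gamma|x|}\quad(|x|\to\infty),\qquad c_\gamma=\frac i{2\xi_\gamma}\int e^{i\xi_\gamma x}S_\gamma\,dx .
\end{equation}
This is an incoming wave. When $E_\gamma<0$, the function $v_\gamma$ decays and we set $c_\gamma=0$. We write $\varrho^\gamma:=\prod\varrho_i^{|\gamma_i|}$, $c_*:=c_{\gamma^*}$ and $\xi_*:=\xi_{\gamma^*}$. Note that $E_{\gamma^*}=\omega(8\mu-9)+\gamma^*\cdot\lambda$.

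\begin{proposition}[Refined profile]\label{profile}
System \eqref{system} has a solution $v_\gamma=\vare|K|^{-\wt(\gamma)}\varrho^\gamma\sv_\gamma$ with the following properties. The bounds in \textup{(i)} and \textup{(ii)} hold in $C^1$ with respect to $(\omega,\varrho)$.
\begin{enumerate}
\item[(i)] The functions $\sv_\gamma$ are bounded in $\la x\ra^{10}H^{100}$, and $k_i^2\lambda_i=O(\kappa^{-2})$. For $i=1,2,3$ we have $\sv_{e_i}=\phi_\omega+O(K^{-2})$ and $\sv_{-e_i}=O(K^{-2})$.
\item[(ii)] $|c_*|=K^{-12}\varrho^{\gamma^*}\mathsf c$, where $\mathsf c$ is bounded and $\mathsf c\gtrsim1$.
\item[(iii)] $G_i=2\gamma_i^*\xi_*|c_*|^2/r_i+O(|K|^{-25})$ and $G_*=O(K^{-24})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the subscript $\omega$.

\emph{Step 1: Existence.} Write $N_\gamma=\vare|K|^{-\wt(\gamma)}\varrho^\gamma\cN_\gamma$. Then $\cN_\gamma$ is a finite sum of terms
\begin{equation}\label{scaledN}
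C\vare^{m-1}|K|^{\wt(\gamma)-\sum_l\wt(\gamma^l)}\,\frac{\prod_l\varrho^{\gamma^l}}{\varrho^\gamma}\,Q^{\alpha+1-m}\prod_{l=1}^m\sv^\sharp_{\gamma^l},\qquad\gamma^1+\dots+\gamma^m=\gamma,\quad 2\le m\le24,
\end{equation}
where $\sv^\sharp_{\gamma}$ is $\sv_\gamma$ or $\overline{\sv_{-\gamma}}$. The quotient is a monomial in $\varrho$. On bounded sets, $\cN_\gamma$ and its derivatives are therefore $O(\vare)$ in $\la x\ra^{-10}H^{100}$. By Lemma \ref{arith}(iv), they are $O(\vare K^{-2})$ when $\gamma=\pm\gamma^{(n)}$.

We take $\sv$ and $d_i:=\kappa^2k_i^2\lambda_i$ as unknowns, with each $d_i$ in a small fixed neighborhood of $-\frac12\|W\phi\|^2$. We solve the linear part of \eqref{system} for each pair $\pm\gamma$, regarding $\cN$ as given.

For $\gamma=0$ we invert $h-W+\omega$ on even functions to find $\operatorname{Re}\sv_0$. We invert $h+W+\omega$ on $Q^\perp$ to find $\operatorname{Im}\sv_0$, and $G_*$ removes the component along $Q$.

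Suppose that $\gamma\neq0$ is not a letter. By Lemma \ref{arith}(i) and (ii), both $E_{\gamma}$ and $E_{-\gamma}$ are at distance at least $\frac12$ from $\{0,-\mu\omega\}$, and one of them has modulus at least $\kappa^2/2$. So both resolvents are bounded and one is $O(\kappa^{-1})$. The pair of equations is solved by a Neumann series.

Suppose that $\gamma$ is a positive letter. Then $E_\gamma=-\mu\omega+\gamma\cdot\lambda$ and $-E_{-\gamma}=2\kappa^2k_\gamma^2+O(1)$. Given $\zeta_\gamma:=\la\sv_\gamma,\phi\ra$, a Neumann series determines $\sv_\gamma-\zeta_\gamma\phi$ and $\sv_{-\gamma}$. Both have size $O(\kappa^{-2}k_\gamma^{-2})|\zeta_\gamma|+O(\|\cN_\gamma\|+\|\cN_{-\gamma}\|)$. The remaining scalar equation is
\begin{equation}\label{scalar}
(\gamma\cdot\lambda+\mathfrak s_\gamma)\zeta_\gamma+i\tilde G_\gamma=O(\|\cN_\gamma\|+\|\cN_{-\gamma}\|),\qquad
\mathfrak s_\gamma=\frac{\|W\phi\|^2}{2\kappa^2k_\gamma^2}+O(\kappa^{-4}k_\gamma^{-4})\in\R .
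\end{equation}
Here the right side is a real-linear functional of $\cN_{\pm\gamma}$. Also $\tilde G_{e_i}=G_i/r_i$, and $\tilde G_\gamma=0$ for the other letters. The leading part of $\mathfrak s_\gamma$ comes from $\la R(E_{-\gamma})W\phi,W\phi\ra$.

For $\gamma=e_i$ we have $\zeta_\gamma=1$. The real part of \eqref{scalar} gives
\[
d_i=-\tfrac12\|W\phi\|^2+O(\kappa^{-2})+O(\vare),
\]
and the imaginary part defines $\tilde G_{e_i}$. For $\gamma=\gamma^{(n)}$ with $|n|\ge2$, the coefficient $\gamma\cdot\lambda+\mathfrak s_\gamma$ is, up to a small relative error,
\[
\frac{\|W\phi\|^2}{2\kappa^2K^2}\Big(\frac1{(1+3n)^2}-\gamma_1-\frac{\gamma_2}4-\frac{\gamma_3}{16}\Big)
=\frac{\|W\phi\|^2}{2\kappa^2K^2}\Big(\frac1{(1+3n)^2}+\frac{27n^2+3n}{32}-1\Big).
\]
The last bracket exceeds $2$. Since $\cN_{\pm\gamma}=O(\vare K^{-2})$, we get $\zeta_\gamma=O(\vare)$.

We have written \eqref{system} as a fixed point equation for $(\sv,d)$. The map equals a function of $\omega$ alone plus a term which is $O(\kappa^{-2})+O(\vare)$ in $C^1$. The contraction principle yields the solution and (i).

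\emph{Step 2: The Fermi golden rule.} As $|K|\to\infty$, only the terms of \eqref{scaledN} with $\sum\wt(\gamma^l)=\wt(\gamma)$ survive. In particular $\sv_{e_i}=\phi+O(\kappa^{-2})+o(1)$ and $\sv_{-e_i}=O(\kappa^{-2})+o(1)$ for all $i$.

Let $\gamma$ be the sum of between $2$ and $11$ letters of the minimal word for $\gamma^*$. These letters form the only minimal word for $\gamma$, so $\wt(\gamma)=|\gamma|$ and $\gamma$ is neither $0$ nor a letter. By Lemma \ref{arith}(iii), $D_{\pm\gamma}\ne0$, so both resolvents are $O(\kappa^{-1})$. The surviving terms of $\cN_{\pm\gamma}$ correspond to partitions of this word. By induction on $|\gamma|$,
\[
\sv_{\pm\gamma}=\vare^{|\gamma|-1}O(\kappa^{-1})+o(1).
\]
Hence the main term of $\cN_{\gamma^*}$ is the one with twelve factors $\phi$. Since $D_{-\gamma^*}\neq0$, we obtain
\[
\sv_{\gamma^*}=\vare^{11}R(E_{\gamma^*})\big(CQ^{\alpha-11}\phi^{12}+O(\kappa^{-1})\big)+o(1).
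\]
Here $C>0$ is the coefficient of $z_0z_3\bar z_1^8\bar z_2^2$ in $(1+z_0+z_3)^q(1+\bar z_1+\bar z_2)^\sigma$.

For even $S$, the amplitude at infinity of $R(E)S$ is a nonzero multiple of $\int S\psi_E$. By scaling we may take $\omega=1$. It remains to show that
\[
I_b:=\int\operatorname{sech}^b(\sigma x)\psi_E\,dx\ne0\qquad\text{for }E>0,\quad b=(\alpha-11+12\sqrt\mu)/\sigma .
\]
Applying $h$ to $\operatorname{sech}^b(\sigma x)$ and pairing with $\psi_E$ gives, for every $b>0$,
\[
(E+\sigma^2b^2)I_b=\big(\sigma^2b(b+1)-q^2\big)I_{b+2}.
\]
The coefficient on the right is positive for $b>\sqrt\mu/\sigma$. Moreover $I_{b+2n}>0$ for large $n$, because $\psi_E(0)=1$. Thus $I_b>0$, and (ii) follows for large $\kappa$.

\emph{Step 3: Flux identities.} Multiply \eqref{system} by $\gamma_i\overline{v_\gamma}$, integrate in $x$, take imaginary parts and sum over $\gamma$. The expression $Vv+W\bar v+N(v)$ is the $\bar v$-derivative of a real polynomial in $v,\bar v$. Its contribution is therefore the integral of a $\Theta_i$-derivative, which vanishes. The boundary terms at $x=\pm\infty$ give
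\begin{equation}\label{flux}
G_ir_i=2\sum_{E_\gamma>0}\gamma_i\xi_\gamma|c_\gamma|^2 .
\end{equation}
If $E_\gamma>0$, then $D_\gamma\ge0$, and $\gamma$ is neither $0$ nor a letter. If in addition $D_\gamma<|K|$ and $\gamma\ne\gamma^*$, then $\wt(\gamma)\ge13$ by Lemma \ref{arith}(iii), so $|c_\gamma|\lesssim|K|^{-13}\varrho^\gamma$. If $D_\gamma\ge|K|$, then $\xi_\gamma\gtrsim|K|^{1/2}$, and \eqref{tail} together with the $H^{100}$ bound gives $|c_\gamma|\lesssim|K|^{-50}\varrho^\gamma$. Since $\varrho^\gamma\le\varrho_i$ when $\gamma_i\ne0$, the formula for $G_i$ follows.

Finally, add the equation for $Q$ to \eqref{system} and pair the sum with $Q+v$ in the same way. Since $f(U)\bar U$ is real, the nonlinearity contributes only terms of degree $25$ in $v$, which are $O(|K|^{-25})$. The boundary terms and the terms $G_ir_i$ are $O(K^{-24})$. Hence $G_*=O(K^{-24})$.
\end{proof}

\begin{lemma}[Matching]\label{match}
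The profile for $K$ at $\varrho=\frac13(1,0,\sqrt2,1)$ and the profile for $-2K$ at $\varrho=\frac13(2,\sqrt8,2,0)$ coincide after relabeling the angles. So do the values of $\Omega_i$ for the modes $5,\ell_{j+1},\ell_{j+2}$.
\end{lemma}

\begin{proof}
The first profile contains only harmonics with $\gamma_1=0$, and the second only harmonics with $\gamma_3=0$. Both solve the version of \eqref{system} with the three modes $5,\ell_{j+1},\ell_{j+2}$ and with the same amplitudes $r_i\sim|K|^{-1}$. The only positive letters in this system are the basis vectors, so no small divisor occurs. Call the two solutions $(v,\lambda)$ and $(v',\lambda')$. Both $v$ and $v'$ are $O(|K|^{-1})$. Subtracting the unscaled equations and inverting as in Step 1 gives
\[
\|v-v'\|\lesssim|K|^{-1}\big(\|v-v'\|+|\lambda-\lambda'|\big),\qquad
|\lambda-\lambda'|\le C\|v-v'\|+\big(O(\kappa^{-2})+o(1)\big)|\lambda-\lambda'| .
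\]
The second estimate is the real part of \eqref{scalar}. Hence $v=v'$ and $\lambda=\lambda'$.
\end{proof}

\section{The approximate cascade and the control waves}
Throughout this section $m_1,m_2$ are given real functions, and $g(t,y)$ is a given function of mean zero. We assume that
\begin{equation}\label{data}
|m_1|+|\dot m_1|+|m_2|\le C_0t_*^{-1-15\delta/2},\qquad\|g\|_{\cA^{1+9\delta}}\le C_0,
\end{equation}
with $C_0$ independent of $\kappa,\vare,j_0$. Define
\[
\omega(t):=1-\int_{t_*}^\infty m_2,\qquad\dot\theta:=\omega+m_1,\quad\theta(T):=T,\qquad\vt:=\theta-t .
\]
For large $T$, \eqref{vt} holds and $|\omega-1|\le t_*^{-7\delta}$.

Starting at time $T$, we run through stages $j=j_0,j_0+1,\dots$. In stage $j$ we use Proposition \ref{profile} with $K=(-2)^j$, $\omega=\omega(t)$ and
\[
\varrho=\tfrac13\Big(\sqrt{4-3\sin^2\varphi},\ \sqrt8\cos\varphi,\ \sqrt{4-2\sin^2\varphi},\ \sin\varphi\Big).
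\]
The angle $\varphi$ increases from $0$ to $\pi/2$ according to
\begin{equation}\label{ode}
\dot\varphi=\frac{18K^2\xi_*|c_*|^2}{\vare^2\sin\varphi\cos\varphi}+|K|^{-23}.
\end{equation}
By Proposition \ref{profile}(ii), the first term is a Lipschitz function of $(\omega,\varphi)$ and is comparable to $K^{-22}\cos^{15}\varphi\,\sin\varphi$. The second term moves $\varphi$ past its two zeros. Stage $j$ therefore has length $\sim|K|^{22+14/15}=|K|^{344/15}$, and
\begin{equation}\label{scales}
|K|\sim t_*^{150\delta},\qquad|K|^{-23}\sim t_*^{-1-10\delta},\qquad|\dot\varphi|\lesssim K^{-22}\lesssim t_*^{-0.95},\qquad\mathfrak a_t(CK)\lesssim|K|\,t_*^{-2\delta}.
\end{equation}
For $i=1,2,3$ we have $r_i\pt_\varphi r_i=\frac19\gamma_i^*\vare^2K^{-2}\sin\varphi\cos\varphi$. So Proposition \ref{profile}(iii) gives
\begin{equation}\label{rdot}
\dot r_i=G_i+O(K^{-24})\quad(i=1,2,3),\qquad|\dot r_0|+|G_0|\lesssim|K|^{-23}.
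\end{equation}
The energy of the high modes is asymptotically constant:
\begin{equation}\label{energy}
K^2(r_1^2+4r_2^2+16r_3^2)=\tfrac83\vare^2 .
\end{equation}

Each mode has the phase $\Theta_i=k_iy-\int\Omega_i\,dt$. It starts from the value $k_iy$ when the mode first appears and is continued through the stages in which the mode is active. For $t<T$ we freeze $\varphi=0$. Let $v(t)$ be the resulting profile, and let $K=K(t)$ refer to the current stage. By Lemma \ref{match}, each harmonic has an amplitude which is Lipschitz on all of $\R$ and a frequency which is Lipschitz during its lifetime. The derivatives of $\sv_\gamma$, $\varrho$ and $\Omega_i$ in time are $O(K^{-22})$. Also $\|v(t)\|_{X_t}\lesssim t_*^{-2\delta}$.

The function $v$ is not in $L^2$, so we replace its tails by true incoming waves.

\begin{proposition}[Approximate cascade]\label{approx}
There is a function $\Psi$ such that, for $t>T$,
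\[
(i\pt_t+\Delta_\kappa-\dot\theta)(Q_\omega+\Psi)+f(Q_\omega)+f_\omega(\Psi)=-m_1Q+im_2Q'+\mathcal E,\qquad\|\mathcal E\|_{Y_t}\lesssim t^{-1-19\delta/2},
\]
and
\[
\|\Psi-v\|_{X_t}\lesssim|K|^{-32},\qquad\|\Psi\|_{Z_t}\lesssim t^{-2\delta},\qquad
\Big\|\Psi-\phi\sum_{i=1}^3r_ie^{i\Theta_i}\Big\|_{H^2_xH^s_y}\lesssim t^{-\delta}.
\]
\end{proposition}

\begin{proof}
If $E_\gamma>0$, let $J_\gamma:=\chi(2+2\pt_x^2/E_\gamma)S_\gamma$. Otherwise let $J_\gamma:=0$. Put
\[
v_\gamma^{\rm loc}:=(\pt_x^2+E_\gamma)^{-1}(S_\gamma-J_\gamma).
\]
The symbol applied to $S_\gamma$ is smooth. Hence $v^{\rm loc}_\gamma$ is $O(|K|^{-\wt(\gamma)})$ in $\la x\ra^{-10}H^2$, in $C^1$ with respect to $(\omega,\varrho)$. The refined bounds of Proposition \ref{profile}(i) also hold in this space.

Each $J_\gamma$ has Fourier support in $|\xi|\ge\frac12$. As in Step 3 above, $J_{\gamma^*}=O(K^{-12})$, and all other $J_\gamma$ are $O(|K|^{-13})$, in the same $C^1$ sense. With $J:=\sum J_\gamma e^{i\gamma\cdot\Theta}$ and $v^{\rm loc}:=\sum v_\gamma^{\rm loc}e^{i\gamma\cdot\Theta}$, define
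\begin{equation}\label{adv}
\Psi:=v^{\rm loc}+\mathcal IJ,\qquad\mathcal IJ(t):=i\int_t^\infty e^{i(t-t')\Delta_\kappa}e^{i\theta(t')-i\theta(t)}J(t')\,dt' .
\end{equation}
Then $(i\pt_t+\Delta_\kappa-\dot\theta)\mathcal IJ=J$.

In the integral put $t'=t+\tau$, and freeze the amplitudes and the frequencies at time $t$. The error in the integrand is $O(\la\tau\ra^2|K|^{-32})$ in $\la x\ra^{-10}H^2_xH^s_y$, while the local decay rate is $\la\tau\ra^{-9}$. The frozen integral equals $\sum(\pt_x^2+E_\gamma-i0)^{-1}J_\gamma e^{i\gamma\cdot\Theta}=v-v^{\rm loc}$. This proves the first bound on $\Psi$.

Next, $\|\la x\ra^{10}J\|_{H^2_xH^s_y}\lesssim|K|^{s-13}\lesssim t^{-1/2-50\delta}$. So the free version of \eqref{kato} gives $\|\mathcal IJ\|_{H^2_xH^s_y}\lesssim t^{-50\delta}$. The other two bounds follow from Proposition \ref{profile}(i), $|K|^{s-1}\sim t^\delta$ and $|\omega-1|\le t^{-7\delta}$.

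For the equation we use
\begin{align*}
(i\pt_t+\Delta_\kappa-\dot\theta)Q_\omega+f(Q_\omega)&=-m_1Q_\omega+im_2\pt_\omega Q_\omega,\\
(i\pt_t+\Delta_\kappa-\dot\theta)\Psi&=\sum_\gamma\big(S_\gamma+i\pt_tv_\gamma^{\rm loc}-m_1v_\gamma^{\rm loc}\big)e^{i\gamma\cdot\Theta}.
\end{align*}
We also use \eqref{system}. Terms of $f_\omega(v)$ of degree at least $25$, and harmonics with $|\gamma|>50$, are $O(|K|^{-25})$. Thus $\mathcal E$ consists of the following terms.
\begin{itemize}
\item Terms containing $m_1$ or $m_2=\dot\omega$, multiplied by a factor of size $t^{-2\delta}$. They are $O(t^{-1-19\delta/2})$.
\item Terms of size $|K|^{-23}$ in the harmonics $\pm e_0$, whose $y$-frequency is $\pm5$.
\item Terms of size $K^{-24}$ with $y$-frequency $O(|K|)$. These are $(\dot r_i-G_i)\phi_\omega$ for $i\ge1$, the products of $\dot\varphi$ with amplitudes of size $K^{-2}$, the term $G_*Q_\omega$, and the truncation errors.
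\item The difference $f_\omega(\Psi)-f_\omega(v)$, which is $O(|K|^{-32})$.
\end{itemize}
By \eqref{scales} and \eqref{rdot}, the last three groups are $O(t^{-1-10\delta})$ in $Y_t$.
\end{proof}

The error $\mathcal E$ is integrable in time, but it has components which resonate with the trapped modes. These will be cancelled by the product of a pump $b$ and a probe $p$. Let
\[
\cW\eta:=f_\omega'(v)\eta-V\eta-W\bar\eta,
\]
where primes denote real derivatives. The operator $\cW$ maps $X^\rho$ to $Y^{\rho+2\delta}$.

\begin{proposition}[Control waves]\label{control}
There is a function $\eta=b+p+\eta'$ with $b=b_0$, $p_0=0$ and
\[
\|b\|_{X^{1/2+4\delta}}+\|p\|_{X^{1/2+5\delta}}+\|\eta'\|_{X^{1/2+6\delta}}\lesssim1,
\]
which has the following properties.
\begin{enumerate}
\item[(i)] $\|(\cL_\vt+\cW)\eta\|_{Y^{1.4}}\lesssim1$.
\item[(ii)] The function $\Gamma:=f''(Q)[b,p]\in Y^{1+9\delta}$ has mean zero, and for $t\ge T$
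\[
\|\chi(D)(g[\Gamma]-g)\|_{\cA_t}\le\big(O(\kappa^{-1})+o(1)\big)t^{-1-9\delta}.
\]
\item[(iii)] For $t\ge T$ we have $\|\eta\|_{H^2_xH^s_y}\lesssim T^{-\delta}$ and $\|\eta\|_{L^\infty_xH^s_y}\lesssim t^{-\delta}$. Moreover, $e^{i\theta}\eta-e^{it\Delta_\kappa}u_+\to0$ in $H^2_xH^s_y$ for some $u_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: The pump frequency.} For $\nu>\mu+3$ write
\[
\psi_{\nu-1}e^{-i\nu t}-\cK(W\psi_{\nu-1}e^{i\nu t})=b_1e^{-i\nu t}+b_2e^{i\nu t}.
\]
The functions $b_1,b_2$ of $x$ do not depend on $\kappa$. Since $\Pi$ vanishes at the frequencies $\pm\nu$, \eqref{PcK} gives
\[
b_1=\psi_{\nu-1}+R_1(\nu-1)W\bar b_2,\qquad b_2=R_1(-\nu-1)W\bar b_1 .
\]
Hence $b_1-\psi_{\nu-1}$ and $b_2$ are $O(\nu^{-1/2})$ in $\la x\ra^{10}L^2$. Also $\psi_E=\cos(\sqrt Ex)+O(E^{-1/2})$ in $L^\infty$. Therefore, as $\nu\to\infty$,
\[
\mathfrak c(E):=q\sigma\int Q^{\alpha-1}(\bar b_1+b_2)\,\psi_E\,\phi\,dx\longrightarrow\frac{q\sigma}2\int Q^{\alpha-1}\phi\,dx>0,
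\]
uniformly for $|E+\mu-\nu|\le2$. We fix $\nu\in(\mu-1)(\Z+\frac12)$ so large that $\mathfrak c\ne0$ on this interval. Let $\tilde\chi$ be a smooth cutoff supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Set
\[
a_0(E):=\chi(E+1-\nu),\qquad a_1(E):=\tilde\chi(E+\mu-\nu)/\mathfrak c(E).
\]

\emph{Step 2: Construction.} Define
\[
b^0:=\cF_{a_0,\vt}\big(\mathbf 1_{t\ge T/2}\,t_*^{-1/2-4\delta}e^{-i\nu t}\big),\qquad
p^0:=\cF_{a_1,\vt}\big(\mathbf 1_{t\ge T/2}\,t_*^{1/2+4\delta}e^{-i\nu t}g\big),
\]
and $p^1:=(1+\cB)p^0$. By Lemma \ref{waves} and \eqref{B},
\[
\cL_\vt b^0=W\overline{b^0},\qquad\cL_\vt p^1=\mathcal Rp^0-2\dot\vt\,\cB p^0 .
\]
The last expression is $O(\kappa^{-1})$ in $Y^{1/2+5\delta}$. Put
\[
b:=b^0-\cK_\vt\cL_\vt b^0,\qquad p:=p^1-\cK_\vt\cL_\vt p^1,
\]
and
\[
F^0:=\cL_\vt(b^0+p^1),\qquad F^1:=\cW(b+p)-\cT F^0,\qquad F^{n+1}:=-(\cT+\cW\cK_\vt)F^n\quad(n\ge1).
\]
Then $F^n$ is bounded in $Y^{1/2+4\delta+2n\delta}$. With $n_0:=1720$ and $\eta':=-\sum_{1\le n<n_0}\cK_\vt F^n$, Lemma \ref{drift} gives
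\begin{equation}\label{telescope}
(\cL_\vt+\cW)\eta=F^{n_0}+\sum_{0\le n<n_0}\Pi F^n,\qquad F^{n_0}\in Y^{3/2}.
\end{equation}
The bounds on $b,p,\eta'$ and property (iii) follow from Lemmas \ref{drift} and \ref{waves}.

\emph{Step 3: Proof of \textup{(i)}.} We must show that $\Pi F^n$ is bounded in $Y^{1.4}$. For $L,l>0$ let
\[
\Sigma(L,l):=\{n(\mu-1):n\in\Z,\ |n|\le L\}+\kappa^2\Z+[-l,l].
\]
The values of $\cF_{a_0}$ and $\cF_{a_1}$ have spectrum in $\nu+\Sigma(1,2)$. Each $F^n$ is a finite sum of terms obtained from such functions by admissible operators and by fewer than $6000$ multiplications. The multipliers are $e^{\pm i\vt}$, $\dot\vt$ and the two coefficients of $\cW$. Admissible operators do not enlarge a spectrum which is symmetric about $0$.

Let $\mathsf m$ be one of these multipliers. It is a finite sum of harmonics whose instantaneous frequencies lie in $\Sigma(50\alpha,\frac12)$. This uses $\lambda=O(\kappa^{-2})$ and $|\omega-1|+|\dot\vt|=o(1)$. Take a smooth $\kappa^2$-periodic function $\Xi$ which equals $1$ on this set and is supported in $\Sigma(50\alpha,1)$. Then
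\[
\Xi(i\pt_t)\mathsf m(t)=\sum_{l\in\Z}\Xi_l\,\mathsf m(t+2\pi l\kappa^{-2})
\]
with rapidly decreasing coefficients $\Xi_l$. If we freeze the amplitudes and the instantaneous frequencies at time $t$, the right side becomes exactly $\mathsf m(t)$. By \eqref{vt} and \eqref{scales}, freezing causes an error $O(t_*^{-0.9})$. For the coefficients of $\cW$ this is meant in the norm of multipliers from $X_t$ to $Y_t$.

Replacing each $\mathsf m$ by $\Xi(i\pt_t)\mathsf m$ therefore changes $F^n$ by a bounded element of $Y^{1.4}$. The modified function has spectrum in $\pm\nu+\Sigma(L,6002)$, where $L=L(\alpha)$. Now $\nu$ is at distance $(\mu-1)/2>10^6$ from $(\mu-1)\Z$. Hence, if $\kappa$ is large in terms of $L$ and $\nu$, this set is disjoint from $\Sigma(1,1)$. The multipliers $\chi(D)$ and $\chi(i\pt_t)$ in $\Pi$ are supported in $\Sigma(1,1)$. So $\Pi$ annihilates the modified function, and (i) follows from \eqref{telescope}.

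\emph{Step 4: Proof of \textup{(ii)}.} We have
\[
\Gamma=q\sigma Q^{\alpha-1}(b+\bar b)p+Q^{\alpha-1}\big(q\sigma b+\sigma(\sigma-1)\bar b\big)\bar p,
\]
and the norm of $\Gamma$ in $Y^{1+9\delta}$ is bounded independently of $\kappa$. For $t\ge3T/4$ we may remove $\vt$ and the time cutoff, and move the powers of $t_*$ outside the convolutions. This gives, in $X_t$,
\begin{align*}
b&=t_*^{-1/2-4\delta}\big(b_1e^{-i\nu t}+b_2e^{i\nu t}+o(1)\big),\\
p&=t_*^{1/2+4\delta}\cF_{a_1}(e^{-i\nu t}g)+\big(O(\kappa^{-1})+o(1)\big)t_*^{-1/2-5\delta}.
\end{align*}
Insert the main terms into $\la\Gamma,\phi\ra$. The product of $p$ with the $e^{i\nu t}$ part of $b+\bar b$ gives
\[
e^{i\nu t}(\mathfrak ca_1)(D-\mu)(e^{-i\nu t}g)=\tilde\chi(D)g .
\]
The product of $p$ with the $e^{-i\nu t}$ part has $D$-spectrum in $2\nu+[-2,2]$. Since $g$ has mean zero, the products containing $\bar p$ have $D$-spectrum below $-2\kappa^2+2\mu+2$. So $\chi(D)$ annihilates these terms. Finally, $\chi\tilde\chi=\chi$, and $g[\Gamma]-\la\Gamma,\phi\ra=O(\kappa^{-1})$ in $\cA^{1+9\delta}$ by Lemma \ref{inverse}. This proves (ii).
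\end{proof}

\section{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal C$ be the set of pairs $(F,H)$ which vanish for $t<T$ and satisfy, for almost every $t\ge T$,
\[
\|F_0\|_{Y_t}\le t^{-1-15\delta/2},\qquad\|F-F_0\|_{Y_t}\le t^{-1-9\delta},\qquad\|H\|_{Z_t}\le t^{-5/2}.
\]
It is a closed, bounded and convex subset of the separable Hilbert space $L^2(\R;H^2_xL^2_y)^2$. Hence it is compact and metrizable in the weak topology.

Given $(F,H)\in\mathcal C$, let $m_1=m_1[F]$, $m_2=m_2[F]$ and $g=g[F]$. By Lemma \ref{inverse}, these satisfy \eqref{data}. Let $\omega,\theta,\Psi,\eta,\Gamma$ be as in Section 4. With $\mathcal I$ from \eqref{adv}, put
\[
w:=\cK_\vt(F-\Gamma)+\mathcal IH,\qquad z:=\Psi+\eta+w,\qquad u:=e^{i\theta}(Q_\omega+z).
\]
For $t\ge T$ we have $\|\mathcal IH\|_{Z_t}\lesssim t^{-3/2}$. By Lemma \ref{drift},
\begin{equation}\label{wbound}
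\|w\|_{X_t}\lesssim t^{-1-15\delta/2},\qquad\|w\|_{H^2_xH^s_y}\lesssim t^{-\delta}.
\end{equation}

\emph{Step 1: The residual.} All $O$-terms in this step are measured in $Y_t$. By Taylor's formula and the bounds of Section 4,
\[
f_\omega(z)=f_\omega(\Psi)+f_\omega'(v)(\eta+w)+\tfrac12f''(Q)[b,b]+\Gamma+O(t^{-1-10\delta}).
\]
The largest terms in the remainder are those containing $b\eta'$, $p^2$ or $\Psi b^2$. Next,
\[
i\pt_t+\Delta_\kappa-\dot\theta+f'_\omega(v)=\cL_\vt+\cW .
\]
Since $\Gamma$ has mean zero, Lemmas \ref{inverse} and \ref{drift} and \eqref{wbound} give
\[
(\cL_\vt+\cW)w=F+H-\Gamma+\phi\chi(D)(g[\Gamma]-g)+m_1Q-im_2Q'+O(t^{-1-19\delta/2}).
\]
We add these identities to those of Propositions \ref{approx} and \ref{control}(i). The terms $\Gamma$, $m_1Q$ and $im_2Q'$ cancel. For $t>T$ we obtain
\begin{equation}\label{residual}
e^{-i\theta}\big(i\pt_tu+\Delta_\kappa u+f(u)\big)=(F-\tilde F)+(H-\tilde H),
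\end{equation}
where $\tilde H:=-f(z)$ and
\[
\tilde F=-\tfrac12f''(Q)[b,b]-\phi\chi(D)(g[\Gamma]-g)+O(t^{-1-19\delta/2}).
\]
We extend $\tilde F$ and $\tilde H$ by zero to $t<T$.

\emph{Step 2: The map $(F,H)\mapsto(\tilde F,\tilde H)$ preserves $\mathcal C$.} The first term of $\tilde F$ is independent of $y$ and has size $O(t^{-1-8\delta})$. The second has mean zero and is controlled by Proposition \ref{control}(ii). Thus
\[
\|\tilde F_0\|_{Y_t}\lesssim t^{-1-8\delta},\qquad\|\tilde F-\tilde F_0\|_{Y_t}\le\big(O(\kappa^{-1})+o(1)\big)t^{-1-9\delta}.
\]
By Propositions \ref{approx} and \ref{control}(iii) and by \eqref{wbound}, we have $\|z\|_{Z_t}\lesssim1$ and $\|z\|_{L^\infty_x\cA_t}\lesssim t^{-\delta}$. Hence
\[
\|\tilde H\|_{Z_t}\lesssim\|z\|_{L^\infty_x\cA_t}^{\alpha-1}\|z\|_{Z_t}^2\lesssim t^{-(\alpha-1)\delta}\le t^{-2.9}.
\]
So $(\tilde F,\tilde H)\in\mathcal C$ when $\kappa$ and then $j_0$ are large.

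\emph{Step 3: Continuity.} Let $(F_n,H_n)\rightharpoonup(F,H)$ in $\mathcal C$. Then $m_1[F_n]$ and $m_2[F_n]$ converge pointwise, with the uniform bound \eqref{data}. So $\omega_n$ and $\theta_n$ converge locally uniformly.

In each stage, the right side of \eqref{ode} is positive and Lipschitz. Hence the transition times converge, and so do the angles $\varphi_n$ and the phases $\Theta_n$. It follows that $v_n(t)$ and $\Psi_n(t)$ converge in $X_t$.

The functions $\eta_n$ and $w_n$ are built in finitely many steps. Each step is an admissible operator, the integral $\mathcal I$, or a multiplication by a convergent coefficient. This includes the pump, which converges strongly because it depends only on $\vt_n$. Every term involving $F_n$ or $H_n$ is integrated in time against an integrable kernel. By the uniform bounds, $\eta_n(t)$ and $w_n(t)$ converge weakly in $X_t$ for each $t$.

Point evaluations are continuous on $X_t$, so $z_n\to z$ pointwise and boundedly. Hence $\tilde H_n\to\tilde H$ in the sense of distributions, and the left side of \eqref{residual} converges in the same sense. By \eqref{residual}, so does $\tilde F_n$. These sequences lie in $\mathcal C$, so they converge weakly.

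\emph{Step 4: Conclusion.} By the Schauder--Tychonoff theorem the map has a fixed point. By \eqref{residual}, the corresponding $u$ solves \eqref{eq} for $t>T$. It is locally bounded in time with values in the algebra $H^2_xH^s_y$. By Duhamel's formula it is continuous with values in this space, which is contained in $H^s(\R\times\T)$.

Propositions \ref{approx} and \ref{control}(iii), together with \eqref{wbound} and $\omega(t)\to1$, show that
\[
u(t)-e^{i\theta}Q-e^{it\Delta_\kappa}u_+-\phi\sum_{i=1}^3r_ie^{i\theta+i\Theta_i}\longrightarrow0\quad\text{in }H^2_xH^s_y .
\]
They also show that $\|u(t)-e^{i\theta}Q\|_{H^1}\le C\vare+o(1)$ for all $t\ge T$, with $C$ independent of $\vare$ and $j_0$. By \eqref{scales}, the three active frequencies have size $t^{15/344}$. By \eqref{energy}, $\sum_{i=1}^3k_i^2r_i^2\to\frac83\vare^2$.

The function $\beta^{1/\alpha}u(T+\beta t,\sqrt\beta x,y)$ solves \eqref{nls}. After multiplying $\vare$ by a constant depending on $\beta$, it has all the required properties.
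\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The bounds on the mass and the energy follow from Theorem \ref{main}(i) and $E(Q_\beta)=m_c$. The growth of the Sobolev norms and the lower bound at high frequency follow from (ii) and (iii). Finally, $\|\mathbf 1_{|D_y|>N}\,\cdot\,\|_{H^1}$ is invariant under translations and under the free flow, and it tends to zero as $N\to\infty$ uniformly on compact subsets of $H^1$. A decomposition as in the last assertion would therefore contradict that lower bound.
\end{proof}

\end{document}
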